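\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}

\newcommand{\calP}{\mathcal{P}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\E}{\mathop{\mathrm{E}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\fro}{\mathrm{F}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\one}{\mathbf{1}}

\title{A Characterization of Linear-Sample Estimable Graph Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which properties of $n$-vertex graphs can be tested tolerantly from $O(n)$ uniformly random entries of the adjacency matrix. They are exactly the properties that are testable with a \emph{constant} number of queries. More generally, a graph parameter that is Lipschitz in the edit distance can be estimated with $O(n)$ samples if and only if it can be estimated with $O(1)$ queries.

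We also describe what happens below $n$ samples:
\begin{itemize}
\item A parameter is estimable with $o(n)$ samples if and only if it is asymptotically determined by the densities of trees. If $o(n^{1-1/(k+1)})$ samples suffice, then so do $O(n^{1-1/k})$.
\item Every graph property that has ordinary (non-tolerant) testers with $n^{1-\Omega(1)}$ samples is testable with a constant number of queries. This fails for every sample bound $n^{1-o(1)}$.
\item For every hereditary graph property and all but countably many $\epsilon$, the sample complexity of $\epsilon$-testing is $\Theta(n)$ or $\Theta(n^{1-1/k})$ for an integer $k\ge1$.
\end{itemize}
\end{abstract}

\section{Introduction}

How much does a testing algorithm gain from choosing where to look? For dense graphs, the power of a constant number of chosen queries is well understood~\cite{GGR98,AFNS09,LS10}. So is the power of a constant number of random samples. Blais and Yoshida~\cite{BY} characterized the constant-sample testable properties of Boolean functions, and deduced that the only graph properties among them are essentially conditions on the edge density. Every other graph property therefore needs a growing number of samples. The aim of this work is to find out what becomes testable as that number grows, and at what point samples catch up with queries.

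We identify a graph on $[n]=\{1,\ldots,n\}$ with its adjacency matrix. The distance $\dist(G,H)$ is the fraction of the $\binom n2$ pairs on which $G$ and $H$ differ. A \emph{graph property} $\calP$ is a class of graphs closed under isomorphism; we assume that it contains a graph of every order. A graph $G$ is \emph{$\epsilon$-far} from $\calP$ if $\dist(G,\calP)>\epsilon$. A \emph{query} reveals whether a pair chosen by the algorithm is an edge. A \emph{sample} reveals an independent, uniformly random pair and whether it is an edge. An \emph{$\epsilon$-tester} accepts the graphs in $\calP$ and rejects the $\epsilon$-far graphs, each with probability at least $2/3$.

By a \emph{parameter} we mean an isomorphism-invariant function $\rho$ from graphs to $[0,1]$ such that $|\rho(G)-\rho(H)|\le\dist(G,H)$ for all graphs on the same vertex set. An \emph{$\epsilon$-estimator} outputs $\rho(G)\pm\epsilon$ with probability at least $2/3$. We say that a property is \emph{testable}, or that a parameter is \emph{estimable}, with $O(s(n))$ samples if there is such an algorithm for every $\epsilon>0$, where the implied constant may depend on $\epsilon$. The same convention applies to $o(s(n))$ and to queries. The property $\calP$ is \emph{tolerantly testable} with given resources when the parameter $\dist(\cdot,\calP)$ is estimable with them~\cite{PRR06}. Algorithms may depend on $n$, and their running time is not restricted.

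\subsection{Main results}

Our main result is that linearly many samples have exactly the power of constantly many queries.

\begin{theorem}\label{thm:main}
A parameter is estimable with $O(n)$ samples if and only if it is estimable with $O(1)$ queries. In particular, a graph property is tolerantly testable with $O(n)$ samples if and only if it is testable with $O(1)$ queries.
\end{theorem}

Replacing queries with samples is easy, and the content of the theorem is the converse. An algorithm with $Cn$ samples sees a random graph of average degree about $2C$, with a giant component and many cycles. The theorem says that if such algorithms estimate a parameter, then one bounded-size induced subgraph does so too.

The second result classifies the parameters covered by Theorem~\ref{thm:main} by their sample complexity. Let $t(F,G)$ denote the probability that a uniformly random map $V(F)\to V(G)$ is a homomorphism. The following quantity measures how far $\rho$ is from being a function of the densities of small trees.

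\begin{definition}
For $k\ge1$, let $\omega_k(\rho)$ be the supremum of $\limsup_n|\rho(G_n)-\rho(H_n)|$ over all sequences of graphs $G_n,H_n$ on $[n]$ such that $t(T,G_n)-t(T,H_n)\to0$ for every tree $T$ with at most $k$ edges. Let $\omega_\infty(\rho)=\inf_k\omega_k(\rho)$.
\end{definition}

\begin{theorem}\label{thm:hierarchy}
Let $\rho$ be a parameter that is estimable with $O(n)$ samples, let $\epsilon>0$, and let $k\ge1$.
\begin{enumerate}
\item[(a)] If $2\epsilon>\omega_k(\rho)$, then $\rho$ has an $\epsilon$-estimator with $O(n^{1-1/k})$ samples.
\item[(b)] If $2\epsilon<\omega_k(\rho)$, then $\rho$ has no $\epsilon$-estimator with $o(n^{1-1/(k+1)})$ samples.
\item[(c)] If $2\epsilon<\omega_\infty(\rho)$, then $\rho$ has no $\epsilon$-estimator with $o(n)$ samples.
\end{enumerate}
\end{theorem}

It follows that an arbitrary parameter is estimable with $o(n)$ samples if and only if $\omega_\infty(\rho)=0$. It is estimable with $o(n^{1-1/(k+1)})$ samples if and only if $\omega_k(\rho)=0$, and then $O(n^{1-1/k})$ samples are enough. The sample complexities up to $n$ thus fall into the levels
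\[
1,\quad n^{1/2},\quad n^{2/3},\quad n^{3/4},\quad\ldots,\quad n.
\]
Every one of these levels occurs.

The third result concerns ordinary testers. These can also be converted to constant-query testers, but the threshold is slightly lower.

\begin{theorem}\label{thm:testers}
\leavevmode
\begin{enumerate}
\item[(a)] Let $c,\epsilon>0$. If a graph property has an $\epsilon$-tester with $O(n^{1-c})$ samples, then for all large $n$ it has a $2\epsilon$-tester whose number of queries depends only on $c$ and $\epsilon$.
\item[(b)] Let $s(n)=n^{1-o(1)}$ and $w(n)\to\infty$. There is a graph property that is testable with $O(s(n))$ samples and tolerantly testable with $O(n\,w(n))$ samples, but is not testable with $O(1)$ queries.
\end{enumerate}
\end{theorem}

Part (b) shows that part (a) is sharp. It also shows that Theorem~\ref{thm:main} fails without tolerance, and fails for every superlinear sample bound. The proof of Theorem~\ref{thm:main} uses compactness and gives no explicit bound on the number of queries.

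\subsection{Applications}

Theorems~\ref{thm:main} and~\ref{thm:testers} turn any superconstant query lower bound for a graph property into a nearly linear sample lower bound. For instance, there are graph properties whose query complexity is unbounded but grows arbitrarily slowly~\cite{GKNR12}. None of them is testable with $n^{0.99}$ samples or tolerantly testable with $O(n)$ samples.

The tools behind the theorems have two more consequences for ordinary testers. The first is that the description of constant-sample testable graph properties in~\cite{BY} remains valid for every sample bound $o(\sqrt n)$.

\begin{corollary}\label{cor:sqrt}
If a graph property $\calP$ has an $\epsilon$-tester with $o(\sqrt n)$ samples, then for all large $n$, every graph on $[n]$ with the same number of edges as some $n$-vertex member of $\calP$ is within distance $\epsilon$ of $\calP$.
\end{corollary}

The second concerns \emph{hereditary} properties, that is, properties closed under vertex deletion. For these, ordinary testers follow the hierarchy of Theorem~\ref{thm:hierarchy}. We count every tester as using at least one sample.

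\begin{corollary}\label{cor:hereditary}
Let $\calP$ be a hereditary graph property. For all but countably many $\epsilon>0$, the sample complexity of $\epsilon$-testing $\calP$ is either $\Theta(n)$ or $\Theta(n^{1-1/k})$ for some integer $k\ge1$.
\end{corollary}

\subsection{Related work}

\paragraph{Sample-based testing.}
The model is due to Goldreich, Goldwasser, and Ron~\cite{GGR98}. The closest earlier result is the constant-sample characterization of Blais and Yoshida~\cite{BY}, which holds over every finite domain. Our results are specific to graphs, but cover the range from $1$ to $n$ samples. Goldreich and Ron~\cite{GR16} showed that bipartiteness has sample complexity $\Theta(n)$. Fei~\cite{Fei26} recently determined the sample complexity of several graph properties in the distribution-free model, where the rates $n$ and $n^{1-1/k}$ also appear. General transformations of constant-query testers into sample-based ones are given in~\cite{GR16,FLV15,DGL23}. We know of no earlier general transformation in the other direction for a growing number of samples.

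\paragraph{Testable graph properties.}
Constant-query testability has been characterized through regular partitions by Alon, Fischer, Newman, and Shapira~\cite{AFNS09}, and through graph limits in~\cite{BCLSV08,LS10}. Fischer and Newman~\cite{FN07} proved that a graph property is testable with $O(1)$ queries if and only if its distance is estimable with $O(1)$ queries. Their theorem reduces the second sentence of Theorem~\ref{thm:main} to the first. Tree densities are known to carry the same information as color refinement, or fractional isomorphism~\cite{Dvo10,DGR18,GR22}. Theorem~\ref{thm:hierarchy} identifies this as the information available to estimators with $o(n)$ samples.

\paragraph{Sparse random graphs.}
Bollob\'as, Borgs, Chayes, and Riordan~\cite{BBCR10} showed that the limit of a dense graph sequence determines the giant component in its sparse random subgraphs. We need a comparison in total variation distance, which is false for general convergent sequences and becomes true after a small edit. Its proof uses the second moment method for the likelihood ratio, as in work on stochastic block models~\cite{MNS15,BMNN16}. Here, however, the hidden structure is an arbitrary quasirandom matrix, of possibly full rank, and it is hidden by a permutation.

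\subsection{Organization}

Sections~\ref{sec:main}, \ref{sec:hierarchy}, and~\ref{sec:testers} prove the three theorems, and Section~\ref{sec:applications} proves the corollaries. The indistinguishability lemma on which Theorem~\ref{thm:main} rests is proved in Section~\ref{sec:key}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first fix notation. Sequences may be indexed by any infinite set of values of $n$, and $G_n,H_n$ always denote graphs on $[n]$. A \emph{graphon} is a symmetric measurable function $U:[0,1]^2\to[0,1]$. Its densities are $t(F,U)=\int\prod_{ij\in F}U(x_i,x_j)\,dx$. We identify an $n\times n$ matrix $A$ with a step function on $[0,1]^2$. This defines $t(F,A)$, the norm $\|A\|_1=n^{-2}\sum|A_{uv}|$, and the \emph{cut norm}
\[
\|A\|_\square=\sup_{S,T}\Big|\int_{S\times T}A\Big|.
\]
For a matrix, the supremum is attained on sets of rows and columns. The operator norm $\|A\|_\op$ and the Frobenius norm $\|A\|_\fro$ are not normalized. For a permutation $\pi$, let $A^\pi_{uv}=A_{\pi(u)\pi(v)}$.

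For a symmetric $M\in[0,1]^{n\times n}$, the random graph $\bbG(M)$ contains each pair $uv$ independently with probability $M_{uv}$. By Chebyshev's inequality, for every graph $G$ on $[n]$,
\begin{equation}\label{eq:rounding}
\dist(\bbG(M),G)\le\|M-G\|_1+o(1)\quad\text{with probability }1-o(1).
\end{equation}
The random graph $\bbG(n,U)$ is $\bbG(M)$ for $M_{uv}=U(x_u,x_v)$, where $x_1,\ldots,x_n$ are independent and uniform in $[0,1]$. We use the following standard facts.

\begin{lemma}[\cite{BCLSV08}; {\cite[Chapters 9--11]{Lov12}}]\label{lem:limits}
\leavevmode
\begin{enumerate}
\item[(a)] Every sequence $G_n$ has a subsequence that, after relabelling, converges in cut norm to a graphon $U$. Along it, $t(F,G_n)\to t(F,U)$ for every graph $F$.
\item[(b)] Almost surely, $t(F,\bbG(n,U))\to t(F,U)$ for every $F$.
\item[(c)] We have $t(F,G_n)-t(F,H_n)\to0$ for every $F$ if and only if the graphs $H_n$ can be relabelled so that $\|G_n-H_n\|_\square\to0$.
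\end{enumerate}
\end{lemma}

Call $\rho$ \emph{continuous} if $\|G_n-H_n\|_\square\to0$ implies $\rho(G_n)-\rho(H_n)\to0$. It is well known that this is equivalent to being estimable with $O(1)$ queries~\cite{GT03,BCLSV08}. Indeed, by Lemma~\ref{lem:limits}(c), continuity means that for every $\epsilon$ and all large $n$, finitely many densities known to constant precision determine $\rho$ up to $\epsilon$. These densities can be estimated with $O(1)$ queries. Conversely, a $q$-query algorithm has nearly the same output distribution on randomly relabelled copies of two large graphs whose densities of graphs with at most $2q$ vertices are close.

It therefore suffices to prove that $\rho$ is estimable with $O(n)$ samples if and only if it is continuous.

\subsection{Overview of the proof}

\paragraph{Continuity implies estimability.}
A graph has only $2^{O(n)}$ cuts, so $O(n)$ samples estimate all of them at once.

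\paragraph{Estimability implies continuity.}
We would like to say that $Cn$ samples cannot distinguish two graphs that are very close in cut norm. This is false. Samples measure tree densities with vanishing error, and these measurements can reveal fine structure through tiny differences between degrees. Theorem~\ref{thm:testers}(b) exploits exactly this.

We show that such imbalances are the only obstacle. After a small edit, a graph becomes a block matrix $W$ plus a quasirandom matrix $D$ whose rows sum to exactly zero on every block. The following lemma says that $D$ is then invisible.

\begin{lemma}[Indistinguishability lemma]\label{lem:key}
Fix an integer $r\ge1$ and reals $C\ge1$ and $\beta>0$. For each $n$, let $V_1,\ldots,V_r$ be an equipartition of $[n]$. Let $W\in[\beta,1-\beta]^{n\times n}$ be symmetric and constant on each block $V_a\times V_b$. Let $D$ be a symmetric matrix such that
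\begin{equation}\label{eq:balanced}
W+D\in[0,1]^{n\times n},\qquad\sum_{v\in V_a}D_{uv}=0\ \text{ for all }u,a,\qquad\|D\|_\op=o(n).
\end{equation}
Let $\pi$ be a uniformly random permutation that maps each part to itself. Then the total variation distance between $\lfloor Cn\rfloor$ samples from $\bbG(W+D^\pi)$ and $\lfloor Cn\rfloor$ samples from $\bbG(W)$ is $o(1)$.
\end{lemma}

Two graphs that are close in cut norm can be given the same $W$. An estimator run on $\bbG(W)$ must then approximate the parameter of both, so the two values are close.

\subsection{Continuity implies estimability}

\begin{lemma}\label{lem:easy}
Every continuous parameter is estimable with $O(n)$ samples.
\end{lemma}

\begin{proof}
Given $\epsilon$, choose $\delta>0$ such that for large $n$, $\|G-H\|_\square\le\delta$ implies $|\rho(G)-\rho(H)|\le\epsilon$. By Hoeffding's inequality and a union bound, $O(n/\delta^2)$ samples estimate all $4^n$ numbers $n^{-2}\sum_{u\in S,v\in T}G_{uv}$ to within $\delta/2$ with probability at least $2/3$. Output $\rho(H)$ for any graph $H$ that matches all the estimates to within $\delta/2$. When the estimates are accurate, $G$ is such a graph, and every such graph satisfies $\|G-H\|_\square\le\delta$.
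\end{proof}

\subsection{Estimability implies continuity}

We begin with the edit. Its first step is a standard one in the theory of graph limits~\cite{LS10}.

\begin{lemma}\label{lem:balance}
Suppose that $\|G_n-U\|_\square\to0$. Let $U'$ be a graphon with values in $[\beta,1-\beta]$, where $\beta>0$, that is constant on the cells of the uniform $r\times r$ grid. Let $W$ be the $n\times n$ matrix with the same block values on an equipartition of $[n]$ into $r$ intervals. Then there are symmetric matrices $D$ that satisfy~\eqref{eq:balanced} and
\[
\|W+D-G_n\|_1\le\|U-U'\|_1+o(1).
\]
\end{lemma}

\begin{proof}
Define $f=(U'-U)_+/(1-U)$ and $g=(U-U')_+/U$, with $0/0=0$. Both take values in $[0,1]$. Consider the graphon $M_0=G_n+f(1-G_n)-gG_n$. Since $U'=U+f(1-U)-gU$, we have
\[
M_0-U'=(1-f-g)(G_n-U).
\]
For any fixed bounded measurable $h$, we have $\|h(G_n-U)\|_\square\to0$, as one sees by approximating $h$ in $L^1$ by step functions. Hence $\|M_0-U'\|_\square\to0$ and
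\[
\|M_0-G_n\|_1=\int\big(f(1-G_n)+gG_n\big)\longrightarrow\int\big(f(1-U)+gU\big)=\|U-U'\|_1.
\]
Let $M$ be the matrix obtained by averaging $M_0$ over the cells of the $n\times n$ grid. Averaging contracts both norms, and $\|W-U'\|_1\to0$. So $\|M-G_n\|_1\le\|U-U'\|_1+o(1)$, and $D_0=M-W$ has cut norm $\delta=o(1)$.

Call a vertex $u$ \emph{bad} if row $u$ of $D_0$ has mean larger than $\sqrt\delta$ in absolute value on some part. Applying the cut norm bound to each part and each sign shows that there are $O(\sqrt\delta\,n)$ bad vertices. Let $D_1$ be $D_0$ with the bad rows and columns set to zero. Then $W+D_1\in[0,1]^{n\times n}$, and every row of $D_1$ has mean $O(\sqrt\delta)$ on every part.

Let $\Pi$ be the orthogonal projection onto the vectors that are constant on each part, and let $D_2=(I-\Pi)D_1(I-\Pi)$. The rows of $D_2$ sum to zero on every part, and its entries differ from those of $D_1$ by at most some $\gamma=O(\sqrt\delta)$. Put $D=\frac{\beta}{\beta+\gamma}D_2$. Then
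\[
W+D=\frac{\beta}{\beta+\gamma}(W+D_2)+\frac{\gamma}{\beta+\gamma}W\in[0,1]^{n\times n}.
\]
Finally, $\|D-D_0\|_1=o(1)$. This gives the claimed distance bound and $\|D\|_\square=o(1)$. Since the entries of $D$ lie in $[-1,1]$, we get $\|D\|_\op^4\le\mathrm{tr}(D^4)\le4n^4\|D\|_\square=o(n^4)$.
\end{proof}

\begin{lemma}\label{lem:hard}
Every parameter that is estimable with $O(n)$ samples is continuous.
\end{lemma}

\begin{proof}
Otherwise there are $\epsilon>0$ and graphs with $\|G_n-H_n\|_\square\to0$ and $|\rho(G_n)-\rho(H_n)|>6\epsilon$. Pass to a subsequence and relabel $G_n$ and $H_n$ by the same permutation, so that both converge in cut norm to a graphon $U$. Choose $r$, $\beta$, and $U'$ as in Lemma~\ref{lem:balance} with $\|U-U'\|_1\le\epsilon$. Fix an $\epsilon$-estimator that uses at most $Cn$ samples.

Let $D$ be the matrix given by Lemma~\ref{lem:balance} for $G_n$, and let $\pi$ be as in Lemma~\ref{lem:key}. Since $W^\pi=W$, the graph $\bbG(W+D^\pi)$ is a relabelling of $\bbG(W+D)$. By~\eqref{eq:rounding} and the Lipschitz condition, its parameter is within $2\epsilon$ of $\rho(G_n)$ with probability $1-o(1)$. The estimator's output on this graph is therefore within $3\epsilon$ of $\rho(G_n)$ with probability at least $2/3-o(1)$. By Lemma~\ref{lem:key}, the same is true of its output on $\bbG(W)$.

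The same argument applies to $H_n$, with the same matrix $W$. For large $n$, some output on $\bbG(W)$ is thus within $3\epsilon$ of both $\rho(G_n)$ and $\rho(H_n)$, a contradiction.
\end{proof}

Lemmas~\ref{lem:easy} and~\ref{lem:hard} together prove Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:hierarchy}}\label{sec:hierarchy}

Theorem~\ref{thm:main} lets us replace arbitrary graphs by the random graphs $\bbG(n,U)$. What remains are two routine estimates.

\begin{lemma}\label{lem:trees}
If $T$ is a tree with at most $k$ edges, then $t(T,G)$ can be estimated to any constant accuracy and confidence with $O(n^{1-1/k})$ samples.
\end{lemma}

\begin{proof}
Let $p=Kn^{-1-1/k}$ for a large constant $K$. A Poisson number of samples with mean $-\binom n2\ln(1-p)=O(Kn^{1-1/k})$ reveals each pair independently with probability $p$. By Markov's inequality, we may abort if this number exceeds a large multiple of its mean.

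Suppose that $T$ has $m$ edges. Let $X$ count the injective maps $V(T)\to[n]$ that send every edge to a revealed edge of $G$, and let $Y=X/(n^{m+1}p^m)$. Then $\E Y=t(T,G)+O(1/n)$. Consider the pairs of maps whose images share a forest with $j\ge1$ edges, and hence at least $j+1$ vertices. Their contribution to the variance of $Y$ is $O(n^{-j-1}p^{-j})=O(1/K)$, since $j\le k$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:forest}
Let $k\in\{1,2,\ldots,\infty\}$ and $s=o(n^{1-1/(k+1)})$, where $1/\infty=0$. With probability $1-o(1)$, $s$ random pairs form a forest whose components have at most $k$ edges. Consequently, if two graphons $U,U'$ have the same densities of all trees with at most $k$ edges, then $s$ samples from $\bbG(n,U)$ and from $\bbG(n,U')$ are at total variation distance $o(1)$.
\end{lemma}

\begin{proof}
Let $p=s/\binom n2$. Any $m$ given pairs are all sampled with probability at most $p^m$. The expected number of cycles is at most $\sum_{\ell\ge3}(np)^\ell=o(1)$. For finite $k$, the expected number of trees with $k+1$ edges is $O(n^{k+2}p^{k+1})=o(1)$.

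Now condition on the sampled pairs forming such a forest. A subforest $F$ is contained in $\bbG(n,U)$ with probability $t(F,U)$, which is the product of the densities of its components. By inclusion--exclusion, these probabilities determine the distribution of the labels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
Suppose that $2\epsilon>\omega_k(\rho)$. Then there is $\gamma>0$ such that for large $n$, any two graphs whose densities of trees with at most $k$ edges differ by at most $\gamma$ have parameters within $2\epsilon$ of each other. Estimate these densities to within $\gamma/2$ by Lemma~\ref{lem:trees}. Output the midpoint of the range of $\rho$ over the graphs that match the estimates to within $\gamma/2$. This proves (a).

For (b) and (c), let $2\epsilon<\omega_k(\rho)$, where now $k=\infty$ is allowed. Use Lemma~\ref{lem:limits}(a), together with a diagonal choice when $k=\infty$. We obtain sequences $G_n,H_n$ with $\lim|\rho(G_n)-\rho(H_n)|>2\epsilon$ whose limits $U,U'$ agree on all trees with at most $k$ edges. By Lemma~\ref{lem:hard}, $\rho$ is continuous. So Lemma~\ref{lem:limits}(b,c) gives
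\[
\rho(\bbG(n,U))-\rho(G_n)\to0\quad\text{and}\quad\rho(\bbG(n,U'))-\rho(H_n)\to0
\]
almost surely. An $\epsilon$-estimator therefore distinguishes $\bbG(n,U)$ from $\bbG(n,U')$ with advantage at least $1/3-o(1)$. By Lemma~\ref{lem:forest}, it cannot use $o(n^{1-1/(k+1)})$ samples.
\end{proof}

To see that every level occurs, let $S_k$ be the star with $k$ edges and let $\rho=t(S_k,\cdot)/k$. Clearly $\omega_k(\rho)=0$. For $k\ge2$, choose $f,g:[0,1]\to[0,1]$ with equal moments of orders $1,\ldots,k-1$ and different $k$th moments. The density of a tree $T$ in the graphon $f(x)f(y)$ is $\prod_{v\in V(T)}\int f^{\deg v}$. So this graphon and $g(x)g(y)$ agree on all trees with fewer than $k$ edges and differ on $S_k$, which gives $\omega_{k-1}(\rho)>0$. For the top level, the balanced complete bipartite graphon and the constant graphon $1/2$ agree on all trees. Hence the distance to bipartiteness has $\omega_\infty>0$.

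\section{Proof of Theorem~\ref{thm:testers}}\label{sec:testers}

An ordinary tester need not accept graphs that are merely close to $\calP$, so we can no longer edit both graphs. Instead we keep $G\in\calP$ fixed and edit only $H$, until its small tree densities are \emph{exactly} those of $G$.

\subsection{What a tester sees}

The first lemma shows that matching these densities is enough. It is in the spirit of the finite de Finetti theorem of Diaconis and Freedman~\cite{DF80}.

\begin{lemma}\label{lem:perm}
Fix $k\ge1$ and let $s=o(n^{1-1/(k+1)})$. Let $M,M'\in[0,1]^{n\times n}$ be symmetric, with $t(T,M)=t(T,M')$ for every tree $T$ with at most $k$ edges. For a uniformly random permutation $\pi$ of $[n]$, $s$ samples from $\bbG(M^\pi)$ and from $\bbG((M')^\pi)$ are at total variation distance $o(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:forest}, we may condition on the sampled pairs forming vertex-disjoint trees $T_1,\ldots,T_m$ with at most $k$ edges each, where $m\le s$. For $R\subseteq[n]$, let $\mu_{i,R}$ be the distribution of the labels of $T_i$ when it is placed in $\bbG(M)$ by a uniformly random injection into $R$. Write $\mu_i=\mu_{i,[n]}$.

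Placing the vertices of $T_i$ independently, and then labelling its edges independently according to $M$, changes $\mu_i$ by $O(1/n)$. The resulting distribution is determined by the tree densities of $M$. It thus suffices to show that the joint distribution of the labels is within $o(1)$ of $\mu_1\times\cdots\times\mu_m$.

Condition on the labels of $T_1,\ldots,T_{i-1}$ and on the values of $\pi$ on their vertices. The labels of $T_i$ then have distribution $\mu_{i,R}$, where $R$ is the set of unused values. This set is obtained from $[n]$ by removing at most $2s$ random elements, one at a time. Fix a labelling $y$ of $T_i$, and write $X_R=\mu_{i,R}(y)$ and $q=|V(T_i)|$. For $u\in R$, let $g(u)\in[0,1]$ be the probability of $y$ given that the injection into $R$ uses $u$. Then $\E_{u\in R}g(u)=X_R$ and
\[
X_{R\setminus\{u\}}-X_R=\frac{q}{|R|-q}\big(X_R-g(u)\big).
\]
So $X_R$ evolves as a martingale, and each step has conditional variance $O(X_R/n^2)$. The final value has mean $\mu_i(y)$ and variance $O(s/n^2)\,\mu_i(y)$. Summing over the at most $2^k$ labellings gives
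\[
\E_R\mathrm{KL}(\mu_{i,R}\,\|\,\mu_i)\le\E_R\chi^2(\mu_{i,R}\,\|\,\mu_i)=O(s/n^2).
\]
By the chain rule and convexity, the joint distribution has KL divergence $O(s^2/n^2)$ from the product. Pinsker's inequality completes the proof.
\end{proof}

\subsection{Exact correction}

The next lemma supplies the edit. It makes no assumption on the subspace other than its dimension.

\begin{lemma}\label{lem:correct}
For all $d\ge1$ and $\gamma>0$ there is $\delta>0$ with the following property. Let $G,H$ be graphs on $[n]$ with $\|G-H\|_\square\le\delta$, and let $\calV\subseteq\mathbb R^n$ be a subspace of dimension at most $d$. Then there is a symmetric $M\in[0,1]^{n\times n}$ such that $\|M-H\|_1\le\gamma$ and $Mf=Gf$ for all $f\in\calV$.
\end{lemma}

\begin{proof}
Write $\langle A,B\rangle=n^{-2}\sum A_{uv}B_{uv}$, and let $A\circ B$ denote the entrywise product. Let $\calK$ be the compact convex set of symmetric $M\in[0,1]^{n\times n}$ with $\|M-H\|_1\le\gamma$. Let $\Pi$ be the orthogonal projection onto $\calV$.

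Suppose that $G\Pi\notin\{M\Pi:M\in\calK\}$. Then there is a matrix $Y$ with $\langle Y,M\Pi\rangle<\langle Y,G\Pi\rangle$ for all $M\in\calK$. The matrix $L=Y\Pi+\Pi Y^{\top}$ is symmetric, has rank at most $2d$, and satisfies
\begin{equation}\label{eq:separate}
\langle L,M-G\rangle<0\quad\text{for all }M\in\calK.
\end{equation}

Let $\eta=\gamma/8$. A \emph{threshold matrix} is a matrix of the form $\one[\pm L>y]$ or $\one[\pm L\ge y]$ for a real $y$. We claim that if $\delta$ is small enough in terms of $d$ and $\gamma$, then
\begin{equation}\label{eq:threshold}
|\langle R,G-H\rangle|\le\eta\quad\text{for every threshold matrix }R.
\end{equation}
The rows of $R$ are positivity sets of functions from a space of dimension at most $2d+1$, so they form a set system of VC dimension at most $2d+1$. By the packing bound for such systems~\cite{Hau95}, there are $N=N(d,\eta)$ vectors in $\{0,1\}^n$ such that each row differs from one of them in at most $\eta n/2$ places. Replacing each row by that vector turns $R$ into a sum of at most $N$ indicators of rectangles. Hence $|\langle R,G-H\rangle|\le\eta/2+N\delta$, and we take $\delta=\eta/(2N)$.

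We now contradict~\eqref{eq:separate} by changing $H$ to $A=\one[L>0]$ on the entries where $|L|$ is largest. For $\tau\ge0$ and $\theta\in[0,1]$, let
\[
S=\one[|L|>\tau]+\theta\,\one[|L|=\tau].
\]
Lower $\tau$ through the positive values of $|L|$, raising $\theta$ from $0$ to $1$ at each of them. The quantity $\|S\circ(A-G)\|_1$ grows continuously from $0$. Stop when it equals $\gamma/2$. If it never does, take $\tau=\theta=0$. In both cases $S$ vanishes wherever $L$ does. Define
\[
M=S\circ A+(1-S)\circ H\qquad\text{and}\qquad S'=S\circ\sgn(L).
\]
The matrix $S'$ is a difference of two convex combinations of threshold matrices. By~\eqref{eq:threshold},
\[
\|M-H\|_1=\langle S',A-H\rangle=\|S\circ(A-G)\|_1+\langle S',G-H\rangle\le\gamma/2+2\eta\le\gamma,
\]
so $M\in\calK$. Next,
\[
\langle L,M-G\rangle=\langle S\circ L,A-G\rangle+\langle(1-S)\circ L,H-G\rangle.
\]
The first term is at least $\tau\|S\circ(A-G)\|_1=\tau\gamma/2$. For the second term, we have the identity
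\[
(1-S)\circ L=\int_0^\tau\big(\one[L>y]-\one[-L>y]\big)\,dy-\tau S'.
\]
By~\eqref{eq:threshold}, the second term is at least $-4\tau\eta=-\tau\gamma/2$. So $\langle L,M-G\rangle\ge0$, contradicting~\eqref{eq:separate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:testers}(a)]
Choose $k\ge1$ with $1/(k+1)<c$. Let $d$ be the number of rooted trees with at most $k$ edges, and let $\delta$ be given by Lemma~\ref{lem:correct} for $\gamma=\epsilon/2$. We claim that for large $n$, if $G\in\calP$ and $\|G-H\|_\square\le\delta$, then $\dist(H,\calP)\le2\epsilon$.

For a rooted tree $T$ and a matrix $M$, define a vector $f_T^M\in\mathbb R^n$ recursively. If $T$ is a single vertex, it is the all-ones vector. Otherwise it is the entrywise product of the vectors $Mf_{T'}^M$ over the subtrees $T'$ rooted at the children of the root. The entries of $f_T^M$ sum to $n^{|V(T)|}t(T,M)$.

Let $\calV$ be the span of the vectors $f_T^G$ for trees with at most $k$ edges, and take $M$ from Lemma~\ref{lem:correct}. By induction, $f_T^M=f_T^G$ for all these trees, and so $t(T,M)=t(T,G)$. The tester accepts a random relabelling of $G$ with probability at least $2/3$. By Lemma~\ref{lem:perm}, it accepts $\bbG(M^\pi)$ with probability at least $2/3-o(1)$. But if $H$ were $2\epsilon$-far from $\calP$, then by~\eqref{eq:rounding} this graph would be $\epsilon$-far with probability $1-o(1)$. This proves the claim.

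By Lemma~\ref{lem:limits}(c), there are $\zeta>0$ and a finite family of graphs, depending only on $\delta$, such that two large graphs on $[n]$ whose densities on this family differ by at most $\zeta$ are within $\delta$ in cut norm after relabelling. The new tester estimates these densities to within $\zeta/2$ by queries. It accepts if some $n$-vertex member of $\calP$ matches the estimates to within $\zeta/2$. By the claim, this is a $2\epsilon$-tester.
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:testers}(b)]
Let $R_k$ be $k$-vertex graphs with pairwise distinct rows that converge in cut norm to the constant graphon $1/2$. Random graphs have these properties. Choose positive weights $a_1,\ldots,a_k$ with sum $1$ and $\sum_i|a_i-1/k|\le1/k$ such that the weighted degrees $d_i=\sum_ja_jR_k(i,j)$ are distinct. A generic choice works because the rows are distinct. Let $G_{k,n}$ be the $n$-vertex blow-up of $R_k$ with classes of sizes $a_in\pm1$.

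Fix $k$, and let $\ell_i$ be the polynomial of degree $k-1$ with $\ell_i(d_j)=\one[i=j]$. For a graph $H$ on $[n]$, write $d(u)=\deg(u)/n$. The quantities
\[
\E_u\prod_i(d(u)-d_i)^2,\qquad\E_u\ell_i(d(u)),\qquad\E_{u,v}H_{uv}\,\ell_i(d(u))\,\ell_j(d(v))
\]
are linear combinations of densities of trees with at most $2k$ edges. For $H=G_{k,n}$ they tend to $0$, $a_i$, and $a_ia_jR_k(i,j)$, respectively.

Conversely, suppose that they are sufficiently close to these values for some large graph $H$. The first forces almost every $d(u)$ to be close to some $d_i$. Group the vertices by the nearest $d_i$. The second forces the groups to have sizes close to $a_in$. The third forces the density between groups $i$ and $j$ to be close to $R_k(i,j)\in\{0,1\}$. So $H$ is within distance $1/k$ of a copy of $G_{k,n}$. By Lemma~\ref{lem:trees}, being isomorphic to $G_{k,n}$ therefore has a $(1/k)$-tester with $O_k(n^{1-1/(2k)})$ samples. This is at most $s(n)$ for all $n$ beyond some $n_k$.

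Let $k(n)\to\infty$ so slowly that, for large $n$, we have $n\ge n_{k(n)}$, $k(n)^2\le n$, and $\log k(n)\le w(n)$. Let $\calP$ consist of the copies of the graphs $G_{k(n),n}$. Then $\calP$ is testable with $O(s(n))$ samples. It has at most $k(n)^n$ members on $[n]$, so $O(n\,w(n))$ samples estimate the distance to all of them at once.

The members of $\calP$ converge to the constant graphon $1/2$, and so does $\bbG(n,1/2)$. By Hoeffding's inequality and a union bound, the latter is $1/3$-far from $\calP$ with probability $1-o(1)$. Hence $\dist(\cdot,\calP)$ is not continuous, and $\calP$ is not testable with $O(1)$ queries.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Testing with fewer than \texorpdfstring{$\sqrt n$}{sqrt(n)} samples}

\newtheorem*{sqrtcor}{Corollary~\ref{cor:sqrt}}
\begin{sqrtcor}[Restated]
If a graph property $\calP$ has an $\epsilon$-tester with $o(\sqrt n)$ samples, then for all large $n$, every graph on $[n]$ with the same number of edges as some $n$-vertex member of $\calP$ is within distance $\epsilon$ of $\calP$.
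\end{sqrtcor}

\begin{proof}
Suppose that $H$ has as many edges as $G\in\calP$. By Lemma~\ref{lem:perm} with $k=1$, the tester accepts a random relabelling of $H$ with probability at least $2/3-o(1)$. So for large $n$, the graph $H$ is not $\epsilon$-far from $\calP$.
\end{proof}

\subsection{Hereditary properties}

We use two known facts about a hereditary property $\calP$. It is testable with $O(1)$ queries~\cite{AS08}. Moreover, $\dist(\cdot,\calP)$ converges along every sequence of graphs whose orders tend to infinity and whose densities all converge~\cite{LS10}.

\newtheorem*{heredcor}{Corollary~\ref{cor:hereditary}}
\begin{heredcor}[Restated]
Let $\calP$ be a hereditary graph property. For all but countably many $\epsilon>0$, the sample complexity of $\epsilon$-testing $\calP$ is either $\Theta(n)$ or $\Theta(n^{1-1/k})$ for some integer $k\ge1$.
\end{heredcor}

\begin{proof}
Let $k(\epsilon)$ be the least $k\ge1$ with the following property: for some $\gamma>0$ and all large $n$, every $G\in\calP$ and every $\epsilon$-far $H$ on $[n]$ differ by more than $\gamma$ in the density of some tree with at most $k$ edges. Set $k(\epsilon)=\infty$ if there is no such $k$. Then $O(n^{1-1/k(\epsilon)})$ samples suffice. This follows from Lemma~\ref{lem:trees} when $k(\epsilon)$ is finite, and from Theorem~\ref{thm:main} otherwise.

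Each of the countably many level sets of $k(\cdot)$ has at most one largest element. For every other $\epsilon$, there is $\epsilon'>\epsilon$ with $k(\epsilon')=k(\epsilon)$. Call this value $k$; we may assume $k\ge2$. Then there are graphs $G_n\in\calP$ and $\epsilon'$-far graphs $H_n$ whose limits $U,U'$ agree on all trees with fewer than $k$ edges.

A graph outside $\calP$ is not an induced subgraph of any $G_n$, so its induced density in $U$ is zero. Thus $\bbG(n,U)\in\calP$ almost surely, for every $n$. By the second fact above and Lemma~\ref{lem:limits}(b), $\dist(\bbG(n,U'),\calP)$ converges almost surely to $\lim\dist(H_n,\calP)\ge\epsilon'$. An $\epsilon$-tester must therefore distinguish $\bbG(n,U)$ from $\bbG(n,U')$ for all large $n$. By Lemma~\ref{lem:forest}, its number of samples is not $o(n^{1-1/k})$ along any subsequence, so it is $\Omega(n^{1-1/k})$.
\end{proof}

\section{Proof of the indistinguishability lemma}\label{sec:key}

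Throughout this section we are in the setting of Lemma~\ref{lem:key}. Implied constants may depend on all the fixed quantities, but not on $n$ or $D$. Note that $|D_{uv}|\le1$. We call a map \emph{admissible} if it sends each vertex into its own part. For a set $F$ of pairs of $[n]$, define
\[
a_F=\E_\pi\prod_{e\in F}D^\pi_e.
\]
We will bound the $\chi^2$-divergence by the series $\sum_{F\ne\emptyset}(\lambda/n)^{|F|}a_F^2$ for a constant $\lambda$. We first show that the terms of any fixed degree tend to zero, and then prove an exponential moment bound that controls the tail.

\subsection{Terms of bounded degree}

\begin{lemma}\label{lem:lowdeg}
For every fixed $m\ge1$, we have $\sum_{|F|=m}a_F^2=o(n^m)$.
\end{lemma}

\begin{proof}
Suppose that $F$ has $m$ edges and covers $v$ vertices. Then $a_F$ is the sum of $\prod_{ij\in F}D_{x_ix_j}$ over the admissible injections $x$ of $V(F)$, divided by their number $\Theta(n^v)$. By M\"obius inversion over the partitions of $V(F)$, this sum is a combination, with bounded coefficients, of $O(1)$ sums $\Sigma(F')$. Here $F'$ is a multigraph with $m$ edges, possibly including loops, obtained from $F$ by identifying vertices in the same part, and $\Sigma(F')$ sums the corresponding product over \emph{all} admissible maps of $V(F')$. We show that $\Sigma(F')=o(n^{(v+m)/2})$.

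If $F'$ has a vertex of degree one, then summing over its image gives $\Sigma(F')=0$ by~\eqref{eq:balanced}. Otherwise all degrees are at least two, with loops counted twice, so $F'$ has $v'\le\min(v,m)$ vertices. The trivial bound $|\Sigma(F')|\le n^{v'}$ then suffices unless $v'=v=m$. In that case $F'=F$ is a simple graph. Fix the images of all vertices other than the two ends of one edge. The remaining sum has the form $f^{\top}Dg$ with $f,g\in[-1,1]^n$. Hence $|\Sigma(F)|\le n^{v-1}\|D\|_\op=o(n^v)$, as required.

It follows that $a_F^2=o(n^{m-v})$, uniformly in $F$. For each $v\le2m$ there are $O(n^v)$ choices of $F$.
\end{proof}

\subsection{An exponential moment bound}

We use Talagrand's inequality in the form given by Klein and Rio, specialized to Euclidean norms.

\begin{lemma}[Talagrand~\cite{Tal96}, Klein and Rio~\cite{KR05}]\label{lem:talagrand}
Let $\xi_1,\ldots,\xi_N$ be independent mean-zero random vectors in a Euclidean space with $\|\xi_j\|\le b$. Let $Z=\|\sum_j\xi_j\|$ and $\sigma^2=\sup_{\|T\|\le1}\sum_j\E(T\cdot\xi_j)^2$. Then for every $y>0$,
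\[
\Pr[Z\ge\E Z+y]\le\exp\Big(-\frac{y^2}{2\sigma^2+4b\E Z+3by}\Big).
\]
\end{lemma}

\begin{lemma}\label{lem:moment}
For every fixed $\lambda>0$,
\[
\E_\pi\exp\Big(\frac\lambda n\sum_{i<j}D_{ij}D^\pi_{ij}\Big)=O(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: replacing the permutation by independent choices.}
We use a coupling and Jensen's inequality, in the manner of Hoeffding's comparison of sampling with and without replacement~\cite{Hoe63}. Let $x:[n]\to[n]$ be a uniformly random admissible map. Choose a uniformly random representative in each nonempty fiber of $x$, and let $\phi(i)$ be the representative of the fiber containing $i$. Let $\pi$ be a uniformly random admissible permutation that agrees with $x$ on the representatives. Then $x_i=\pi(\phi(i))$. Given $\phi$, the restriction of $x$ to the representatives is a uniformly random admissible injection. So $\pi$ is uniform and independent of $\phi$. The distribution of $\phi$ is invariant under conjugation by admissible permutations.

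Fix $i\ne j$ and let $\gamma_{ij}=\Pr[\phi(i)=i,\ \phi(j)=j]$. This number depends only on the parts of $i$ and $j$. It is at least the probability that both fibers are singletons, which tends to $e^{-2}$, so $\gamma_{ij}\ge1/10$ for large $n$. We claim that
\begin{equation}\label{eq:coupling}
\E[D_{x_ix_j}\mid\pi]=\E_\phi D^\pi_{\phi(i)\phi(j)}=\gamma_{ij}D^\pi_{ij}+O(1/n).
\end{equation}
The event $\phi(i)=\phi(j)$ has probability $O(1/n)$, and it contains the events $\phi(i)=j$ and $\phi(j)=i$. Next, condition on $\phi(j)=u$ and $\phi(i)\notin\{i,j,u\}$. By conjugation invariance, $\phi(i)$ is uniform on its part with at most three points removed. So the conditional mean of $D^\pi_{\phi(i)u}$ is $O(1/n)$ by~\eqref{eq:balanced}. The case $\phi(i)=i$ and $\phi(j)\notin\{i,j\}$ is handled in the same way. This proves~\eqref{eq:coupling}.

Let $B$ be obtained from $D$ by dividing each block by the corresponding value of $\gamma_{ij}$. Then $B$ is symmetric, $|B_{ij}|\le10$, and $\|B\|_\op\le10r^2\|D\|_\op=o(n)$. The errors in~\eqref{eq:coupling} contribute $O(1)$ to the exponent. By Jensen's inequality it therefore suffices to prove that
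\begin{equation}\label{eq:independent}
\E_x\exp\Big(\frac\lambda n\sum_{i<j}B_{ij}D_{x_ix_j}\Big)=O(1).
\end{equation}

\emph{Step 2: decoupling.}
We decouple as in the proof of the Hanson--Wright inequality in~\cite{RV13}. A uniformly random set $J\subseteq[n]$ separates each pair with probability $1/2$. By Jensen's inequality again, the left side of~\eqref{eq:independent} is at most the maximum over $J$ of
\[
\E_x\exp\Big(2\lambda\sum_{i\notin J}h_i(x_i)\Big),\qquad\text{where}\quad h_i(u)=\frac1n\sum_{j\in J}B_{ij}D_{ux_j}.
\]
Fix $J$ and condition on $(x_j)_{j\in J}$. The variables $h_i(x_i)$ with $i\notin J$ are independent and bounded by $10$, and they have mean zero by~\eqref{eq:balanced}. Each therefore satisfies
\[
\E e^{2\lambda h_i(x_i)}\le\exp\big(O(\E h_i(x_i)^2)\big)\le\exp\Big(\frac Kn\sum_{u\in[n]}h_i(u)^2\Big)
\]
for a constant $K$. It remains to show that $\E e^{KZ^2}=O(1)$, where $Z^2=\frac1n\sum_{i,u\in[n]}h_i(u)^2$.

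\emph{Step 3: concentration.}
Let $B_j$ and $D_u$ denote columns of $B$ and $D$. Then
\[
Z=\Big\|\sum_{j\in J}\xi_j\Big\|_\fro,\qquad\text{where}\quad\xi_j=n^{-3/2}B_jD_{x_j}^{\top}.
\]
The matrices $\xi_j$ are independent, have mean zero, and satisfy $\|\xi_j\|_\fro\le b=10/\sqrt n$. In particular, $\E Z\le(\E Z^2)^{1/2}\le10$. For every matrix $T$ with $\|T\|_\fro\le1$,
\[
\sum_{j\in J}\E(T\cdot\xi_j)^2\le O(n^{-4})\sum_{j,u}(B_j^{\top}TD_u)^2=O(n^{-4})\|BTD\|_\fro^2\le O(n^{-4})\|B\|_\op^2\|D\|_\op^2,
\]
so $\sigma^2=o(1)$. Finally, the matrix with rows $D_{x_j}^{\top}$, $j\in J$, has Frobenius norm at most $n$. This gives the deterministic bound
\[
Z\le n^{-1/2}\|B\|_\op=o(\sqrt n).
\]
For $y$ up to this bound, the denominator in Lemma~\ref{lem:talagrand} is $o(1)$, and for larger $y$ the probability is zero. So for large $n$, uniformly in $J$, we have $\Pr[Z\ge10+y]\le e^{-4Ky^2}$ for all $y>0$. Since $Z^2\le200+2(Z-10)_+^2$, we conclude that $\E e^{KZ^2}\le2e^{200K}$.
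\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

Suppose that each pair is revealed independently with probability $p=4C/n$. With probability $1-o(1)$ at least $Cn$ pairs are revealed. In that case $\lfloor Cn\rfloor$ independent samples can be simulated, by first drawing their pattern of repetitions and then filling it with distinct random revealed pairs. So it suffices to prove the lemma for this form of observation.

Let $P$ and $Q$ be the distributions of the observation for $\bbG(W+D^\pi)$ and $\bbG(W)$, respectively. If the pair $e$ is revealed with label $y_e\in\{0,1\}$, let
\[
z_e=\frac{y_e-W_e}{W_e(1-W_e)},
\]
and otherwise let $z_e=0$. Under $Q$, the variables $z_e$ are independent, with mean zero and variance $p/(W_e(1-W_e))\le\lambda/n$, where $\lambda=4C/(\beta(1-\beta))$. The likelihood ratio is
\[
\frac{dP}{dQ}=\E_\pi\prod_e(1+D_e^\pi z_e)=\sum_Fa_F\prod_{e\in F}z_e.
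\]
The products on the right are orthogonal under $Q$, so
\[
1+\chi^2(P\,\|\,Q)\le\Phi(\lambda),\qquad\text{where}\quad\Phi(\lambda)=\sum_F(\lambda/n)^{|F|}a_F^2.
\]

Let $\pi'$ be an independent copy of $\pi$. Since the admissible permutations form a group, for $n\ge2\lambda$ we have
\[
\Phi(2\lambda)=\E_{\pi,\pi'}\prod_e\Big(1+\frac{2\lambda}nD_e^{\pi'}D_e^\pi\Big)\le\E_\pi\exp\Big(\frac{2\lambda}n\sum_eD_eD_e^\pi\Big),
\]
which is $O(1)$ by Lemma~\ref{lem:moment}. All the terms of $\Phi$ are nonnegative. So for each fixed $m$, the terms of $\Phi(\lambda)$ with $|F|>m$ sum to at most $2^{-m}\Phi(2\lambda)$. The terms with $1\le|F|\le m$ sum to $o(1)$ by Lemma~\ref{lem:lowdeg}. Letting $n\to\infty$ and then $m\to\infty$ gives $\Phi(\lambda)\to1$. Hence $\chi^2(P\,\|\,Q)\to0$, and the total variation distance tends to zero as well.
\qed

\end{document}
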